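\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{{\rm vol}}

\begin{document}

\title{Meridian lengths of hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct hyperbolic knots in $S^3$ whose meridian lengths converge to $5$, which disproves the conjectured upper bound $4$. We also prove the conjectured upper bound $2$ for alternating knots.
\end{abstract}

\section{Introduction}

\subsection{Preliminaries}

For a hyperbolic knot $K$ in a closed orientable $3$-manifold, let $\ell(K)$ be the length of a geodesic meridian on the boundary of the maximal cusp. The $6$-theorem of Agol \cite{Agol} and Lackenby \cite{Lackenby} gives
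$$\ell(K)\le 6$$
for knots in $S^3$. Adams, Colestock, Fowler, Gillam and Katerman \cite{ACFGK} improved this to $6-7/n$ for knots with $n$ crossings, and to $3-6/n$ for alternating ones. The known examples suggested two stronger statements (see \cite{ACFGK} and the discussions in \cite{Purcell} and \cite{BK}).

\medskip
\noindent{\bf Conjecture A.} {\it Every hyperbolic knot in $S^3$ satisfies $\ell(K)\le4$.}

\medskip
\noindent{\bf Conjecture B.} {\it Every hyperbolic alternating knot satisfies $\ell(K)<2$.}
\medskip

The closest results known to us are the following. Purcell \cite{Purcell} proved $\ell(K)<4$ for a large class of knots obtained by twisting generalized augmented links, and found families in which $\ell(K)$ tends to $4$ from below. Burton and Kalfagianni \cite{BK} gave criteria for the bound $4$ in terms of spanning surfaces. For links of several components, an example of Goerner \cite{Goerner} reaches $\sqrt{21}=4.58\ldots$. Hoffman and Purcell \cite{HP} discuss this example together with long slopes for other kinds of exceptional fillings. For two-bridge knots, the bound $2$ is due to Adams \cite{Adams}.

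Ideal octahedra also appear in the method of Cho and Murakami \cite{CM}, which builds on work of D.~Thurston and Yokota. They assemble a knot complement from ideal octahedra and read the meridian from an annulus in the cusp diagram. Their shapes are assigned by a combinatorial rule under which the meridian condition and many of the edge relations hold automatically. For Conjecture B, we compare the horoballs at one suitably chosen crossing. For Conjecture A, we take a rule under which {\it all} gluing conditions hold automatically, with every octahedron regular. The work then lies in making the cusp belong to a single knot in $S^3$.

\subsection{Main result}

Let $v_8=3.6638\ldots$ be the volume of the regular ideal octahedron. The counterexamples all come from one manifold.

\begin{pro}\label{pro}
There are a compact oriented $3$-manifold $Y$, bounded by seven tori, and a knot $K_\infty$ in its interior with the following properties.
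\begin{enumerate}
\item $N={\rm int}\,Y-K_\infty$ is a complete hyperbolic manifold made of $32$ regular ideal octahedra.
\item The meridian of $K_\infty$ has length $5$ on the maximal cusp of $K_\infty$.
\end{enumerate}
\end{pro}

We construct $Y$ and $K_\infty$ in Section \ref{s3}. The next lemma, proved in Section \ref{s4}, says that $Y$ itself is very simple. We do not count $S^2\times S^1$ as a lens space.

\begin{lem}\label{fill}
Let $M$ be $S^3$ or a lens space. Then $Y$ has an infinite sequence of Dehn fillings homeomorphic to $M$ such that, on each of the seven tori, the filling slopes are pairwise distinct.
\end{lem}

\begin{thm}\label{main}
Let $M$ be $S^3$ or a lens space. There are infinitely many hyperbolic knots $K_k\subset M$ with $\vol(M-K_k)<32v_8$ and
$$\lim_{k\to\infty}\ell(K_k)=5.$$
In particular, Conjecture A is false.
\end{thm}

The {\it crossing arc} at a crossing of a diagram is the vertical arc joining the two strands.

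\begin{thm}\label{alt}
Let $K$ be a hyperbolic knot with a reduced alternating diagram. There is a crossing at which
$$\ell(K)\,e^{\delta/2}<2,$$
where $\delta\geq0$ is the distance between the two horoballs of the maximal cusp that are joined by a lift of the crossing arc. In particular, Conjecture B is true.
\end{thm}

\begin{cor}
The supremum of $\ell(K)$ over hyperbolic alternating knots is $2$, and it is not attained. The supremum over all hyperbolic knots in $S^3$ lies in $[5,6]$.
\end{cor}

\begin{proof}
By the two theorems and the $6$-theorem, we only need the known fact that alternating knots approach $2$. A hyperbolic fully augmented link has disjoint cusp neighborhoods on which the meridians of the knot strands have length $2$ (\cite{FP}, Section 2). Apply this to the Borromean rings and twist $k$ times along both crossing circles. The resulting knots are two-bridge, hence alternating. By Lemma \ref{limit}, their meridian lengths converge to a number that is at least $2$.
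\end{proof}

We do not determine the second supremum.

Section \ref{s2} describes two families of octahedra. Section \ref{s3} defines a triangulation by three permutations and proves Proposition \ref{pro}. Section \ref{s4} identifies $Y$ by means of a Seifert fibration. Both theorems are proved in Section \ref{s5}, and the Appendix contains the one finite computation that is needed.

\section{Two families of ideal octahedra}\label{s2}

\subsection{The case of a knot diagram}

In the decomposition used in \cite{CM}, the octahedron at a crossing has the crossing arc as a diagonal. Its other four vertices are pulled to two points, one above and one below the diagram. Developing around the upper point assigns a horoball to every arc of the diagram, where an arc runs from one undercrossing to the next.

Explicitly, let $K\subset S^3$ be hyperbolic and take the upper point as the base point. Let $m_j$ be the holonomy of the Wirtinger generator of the arc $j$. It is parabolic, so it preserves exactly one horoball $H_j$ in the preimage of the maximal cusp. It translates $\partial H_j$ by the distance $\ell(K)$.

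We use the following known result \cite{SY}, \cite{GMT}. {\it In a reduced alternating diagram of a hyperbolic knot, no crossing arc is homotopic, relative to its endpoints, into the boundary of the knot exterior.}

\begin{lem}\label{cross}
In such a diagram, suppose the arc $j$ passes over a crossing at which the arcs $i$ and $i'$ end. Then $H_{i'}=m_j^{\pm1}H_i$ and $H_i\ne H_j$.
\end{lem}

\begin{proof}
The equality follows from the Wirtinger relation $m_{i'}=m_j^{\pm1}m_im_j^{\mp1}$. The path from the base point down to the arc $i$ can be deformed, with its endpoint sliding on the boundary torus, to a path that goes down to $j$, around part of a meridian, and then along the crossing arc. So a lift of the crossing arc joins $H_j$ to $H_i$. These horoballs differ by the result just quoted.
\end{proof}

\subsection{The case of a triangulation}

A tetrahedron with its vertices truncated and its six edges removed is combinatorially an ideal octahedron. Making this octahedron regular is a known construction; see \cite{CFMP}. We need the following version of it.

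Let $X$ be a closed oriented $3$-manifold obtained by pairing the faces of $n$ tetrahedra. Remove small open balls around the vertices, so that the boundary consists of the triangulated vertex links. Let $g$ be a simplicial, orientation-reversing involution of this boundary which maps no link to itself. Gluing by $g$ gives a closed oriented manifold $X_g$. The truncated edges of $X$ join up to form a link $\mathcal L\subset X_g$. The {\it valence} of an edge of $X$ is the number of edges of tetrahedra identified with it.

\begin{lem}\label{oct}
The manifold $X_g-\mathcal L$ has a complete hyperbolic structure made of $n$ regular ideal octahedra. It has cusp neighborhoods with disjoint embedded interiors such that:
\begin{enumerate}
\item the meridian of the component containing an edge $e$ has length equal to the valence of $e$;
\item if two sides of a triangle of $X$ belong to one component of $\mathcal L$, then the neighborhood of that cusp is maximal.
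\end{enumerate}
\end{lem}

\begin{proof}
Make every octahedron regular, and glue the faces by isometries. Four faces of an octahedron come from faces of the tetrahedron, and four lie in vertex links. Every edge of the octahedron separates faces of different kinds, and its dihedral angle is $\pi/2$. Gluing the faces of the first kind produces the angle $\pi$ along each edge, so the vertex links become totally geodesic. Gluing by $g$ then produces the angle $2\pi$.

Place the vertices of the octahedron at $\infty,0,1,1+i,i,(1+i)/2$ in the upper half-space. Take the horoball of height $1$ at $\infty$ and its images under the symmetries of the octahedron. These six horoballs have disjoint interiors. Each meets only the four faces at its own vertex, and cuts out a unit square. Two of them are tangent on each edge.

An ideal triangle has only one triple of mutually tangent horodiscs at its vertices. Hence every gluing matches the horoballs. Thus there is no shearing around edges, the squares fit together into closed Euclidean tori, and the structure is complete.

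A meridian around $e$ can be drawn in a vertex link. There it consists of one side of a unit square for each occurrence of $e$ in a tetrahedron. It is straight because the link is totally geodesic. This proves (1). Two sides of a triangle of $X$ correspond to adjacent vertices of an octahedron, so in (2) the cusp neighborhood touches itself.
\end{proof}

\section{A triangulation with edges of valence five}\label{s3}

\subsection{Edges and vertex links}

Let $\Omega=\{A_n,B_n,C_n,D_n\mid n\in\Z/8\}$. Define permutations $r$ and $a$ of $\Omega$ by
\begin{equation}\label{ra}
\begin{array}{c|cccc}
x&A_n&B_n&C_n&D_n\\ \hline
rx&B_n&C_{n+1}&A_{n+2}&D_{n+1}\\
ax&C_n&B_{n-2}&D_n&A_n
\end{array}
\end{equation}
Products of permutations act from right to left. The permutation $r^3$ keeps the letter and adds $3$ to the index, so it commutes with $a$. Checking the four columns gives
\begin{equation}\label{rel}
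ar^2a=r.
\end{equation}

For each $x\in\Omega$, take a tetrahedron $\Delta_x$ with vertices $0,1,2,3$. Glue the faces by the order-preserving affine maps
\begin{equation}\label{glue}
(123)_x\longrightarrow(012)_{rx},\qquad (013)_x\longrightarrow(023)_{ax},
\end{equation}
and call the result $X$. In each gluing the two omitted vertices have opposite parity. Hence the standard orientations of the tetrahedra are compatible.

Put $e_x=(01)_x$. Going around this edge, we find
$$(01)_x=(12)_{r^{-1}x}=(23)_{r^{-2}x}=(13)_{a^{-1}r^{-2}x}=(02)_{ra^{-1}r^{-2}x}=(01)_{a^{-1}ra^{-1}r^{-2}x}.$$
The last subscript is $x$ by (\ref{rel}). So the $e_x$ are $32$ distinct oriented edges, each of valence $5$. The edges $01$, $12$, $23$, $02$, $13$ of $\Delta_x$ are, in this order,
\begin{equation}\label{edges}
e_x,\quad e_{rx},\quad e_{r^2x},\quad e_{a^{-1}x},\quad e_{a^{-1}rx}.
\end{equation}
The edge $(03)_x$ is identified only with the edges $(03)_{a^jx}$. We call it $f_{[x]}$, where $[x]$ is the $a$-orbit of $x$.

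By (\ref{rel}) and (\ref{glue}), the vertices of $X$ also correspond to the $a$-orbits, the vertex $j$ of $\Delta_x$ being $[r^jx]$. They are
$$v_n=\{A_n,C_n,D_n\}\ \ (n\in\Z/8),\qquad w_0=\{B_n\mid n\text{ even}\},\qquad w_1=\{B_n\mid n\text{ odd}\}.$$
The edge $f_{[x]}$ runs from $[x]$ to $[r^3x]$. So the $f$-edges form two disjoint circles, with vertices in the cyclic orders
\begin{equation}\label{circles}
\Gamma_1:\ v_0,v_3,v_6,v_1,v_4,v_7,v_2,v_5,\qquad \Gamma_2:\ w_0,w_1.
\end{equation}

Consider the link of a vertex $v$. For $x\in v$, let $O(x)$ be the initial end of $e_x$, and let $I(x)$ be the terminal end of $e_{r^{-1}x}$. Let $P_v^+$ and $P_v^-$ be the ends of the outgoing and incoming $f$-edges. By (\ref{rel}) and (\ref{edges}), the corner $j$ of $\Delta_{r^{-j}x}$ is the following triangle:
\begin{equation}\label{link}
\begin{array}{ll}
j=0:\ \{P_v^+,O(a^{-1}x),O(x)\},\quad&j=1:\ \{O(a^{-1}x),I(x),O(x)\},\\[2pt]
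j=2:\ \{I(x),O(x),I(ax)\},&j=3:\ \{P_v^-,I(x),I(ax)\}.
\end{array}
\end{equation}
Thus the link is a sphere. It consists of the side of an antiprism, with the zigzag
\begin{equation}\label{zigzag}
\ldots,\ I(x),\ O(x),\ I(ax),\ O(ax),\ \ldots,
\end{equation}
and two caps with poles $P_v^\pm$. In particular, $X$ is a closed oriented $3$-manifold. The pole $P_v^+$ and the direction of (\ref{zigzag}) determine the orientation of the link by the same rule for every $v$, since the rule can be read at the corner $0$ of a tetrahedron.

\subsection{Gluing the vertex links}

Define a permutation $\varphi$ of $\Omega$ by $\varphi B_n=B_{n+1}$ and the four cycles
\begin{equation}\label{phi}
\begin{array}{ll}
(A_0\ A_3\ D_0\ D_3\ C_0\ C_3),\quad&(A_2\ A_5\ D_2\ D_5\ C_2\ C_5),\\[2pt]
(A_4\ C_7\ D_4\ A_7\ C_4\ D_7),&(A_6\ C_1\ D_6\ A_1\ C_6\ D_1).
\end{array}
\end{equation}
Then $\varphi^2=a^{-1}$. So $\varphi$ commutes with $a$ and acts on the vertices as an involution, with the pairs
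\begin{equation}\label{pairs}
\{v_0,v_3\},\quad\{v_6,v_1\},\quad\{v_4,v_7\},\quad\{v_2,v_5\},\quad\{w_0,w_1\}.
\end{equation}
The two vertices of each pair are consecutive in (\ref{circles}). On the vertices of the links, define an involution $g$ by
$$I(x)\longleftrightarrow O(\varphi x),\qquad P_v^{\pm}\longleftrightarrow P_{\varphi v}^{\mp}.$$

\begin{lem}\label{connected}
The involution $g$ is simplicial and reverses orientation. In $X_g$, the edges $e_x$ form a single component of $\mathcal L$, and the $f$-edges form seven components.
\end{lem}

\begin{proof}
We have $gO(x)=I(\varphi^{-1}x)=I(a\varphi x)$. Hence $g$ takes the triangles $j=0,1$ of (\ref{link}) for $x$ to the triangles $j=3,2$ for $\varphi x$. So $g$ is simplicial. It preserves the direction of (\ref{zigzag}) and exchanges the poles, so it reverses orientation.

The terminal end of $e_x$ is $I(rx)$, which is glued to the initial end of $e_{\varphi rx}$. The permutation $\varphi r$ is a single cycle of length $32$; it is written out in the Appendix. So the $e_x$ form one component.

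On $\Gamma_1$, each of the four $f$-edges joining a pair in (\ref{pairs}) closes up by itself, and the other four form one component. On $\Gamma_2$, each of the two edges closes up by itself. This gives seven components.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro}]
Let $K_\infty$ be the component formed by the $e_x$, and let $Y$ be the exterior in $X_g$ of the other seven components. Every $e_x$ has valence $5$, and the sides $01$ and $12$ of the triangle $(012)_x$ both belong to $K_\infty$. Now apply Lemma \ref{oct}.
\end{proof}

If $\Omega$ is replaced by one point, the same face pairings give a two-cusped manifold made of one octahedron, and $N$ is a $32$-fold cover of it. The slope of length $5$ is already present there. The cover is chosen so that Lemmas \ref{fill} and \ref{connected} hold together.

\section{Dehn fillings of $Y$}\label{s4}

Let $Z$ be the exterior of $\Gamma_1\cup\Gamma_2$ in $X$. Write $T_i$ for the boundary torus around $\Gamma_i$, and $\mu_i\subset T_i$ for the meridian of $\Gamma_i$. The chains of tetrahedra in the next proof are Boerdijk--Coxeter helices. They are glued side by side as in the well-known decomposition of the $600$-cell into twenty rings.

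\begin{lem}\label{seifert}
The manifold $Z$ is Seifert fibered over an annulus with one exceptional fiber.
\end{lem}

\begin{proof}
Put $\omega=e^{2\pi i/3}$ and $p_j=(\omega^j,j)\in\mathbb C\times\R$. The tetrahedra $p_jp_{j+1}p_{j+2}p_{j+3}$, $j\in\Z$, tile the infinite prism over the triangle with vertices $1,\omega,\omega^2$. Their edges $p_jp_{j+3}$ make up the three vertical edges of the prism. The screw motion $s(z,t)=(\omega z,t+1)$ takes each tetrahedron to the next.

Perform only the first gluing in (\ref{glue}). An $r$-orbit of length $m$ then gives the quotient of the prism by $s^m$, a solid torus fibered by the images of the vertical lines. There are two $r$-orbits. The letters $A,B,C$ form one of length $24$, and the base of its fibration is a triangle. The letter $D$ forms one of length $8$, and its base is a monogon with a cone point of order $3$.

Over each side of these two bases lies an annulus. It consists of the faces $(013)_x$ and $(023)_{rx}$, where $x$ runs through the elements with one fixed letter. Label the side by that letter. The second gluing in (\ref{glue}) takes the edge $03$ to the edge $03$, so it preserves the vertical lines and their direction. It takes the annulus labeled by the letter of $x$ to the one labeled by the letter of $r^{-1}ax$. By (\ref{ra}), it glues $A$ to $B$ and $C$ to $D$.

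Hence the fibrations fit together away from $\Gamma_1\cup\Gamma_2$, which lies over the vertices of the bases. The resulting base is orientable, since both $X$ and the fibers are oriented. Gluing the sides $A$ and $B$ of the triangle therefore gives a disc, and attaching the monogon gives a sphere with two vertices and one cone point. Removing neighborhoods of the two vertices proves the lemma.
\end{proof}

\begin{lem}\label{fold}
The manifold $Y$ is homeomorphic to the exterior in $Z$ of five curves $c_1,\ldots,c_5$. Here $c_1,\ldots,c_4$ are disjoint copies of $\mu_1$ pushed in from $T_1$, and $c_5$ is a copy of $\mu_2$ pushed in from $T_2$.
\end{lem}

\begin{proof}
As a neighborhood of $\Gamma_1\cup\Gamma_2$, take the vertex balls together with thin tubes around the $f$-edges. The link of a vertex $v$, with discs around its poles removed, is then an annulus $W_v\subset\partial Z$. By definition, $Y$ is obtained from $Z$ by gluing $W_v$ to $W_{\varphi v}$ with $g$.

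Write a collar of $T_i$ as $S^1\times Q_i$, where $S^1$ has slope $\mu_i$ and $Q_i$ is an annulus. Then $W_v=S^1\times J_v$, for disjoint intervals $J_v$ on one boundary circle of $Q_i$, arranged in the order (\ref{circles}). The map $g$ exchanges the poles, so it reverses the direction of these intervals. It also reverses orientation, so it preserves the direction of $S^1$. Hence $g:W_v\to W_{\varphi v}$ is isotopic to the product of the identity of $S^1$ and a reflection $J_v\to J_{\varphi v}$. Replacing $g$ by this product does not change the homeomorphism type of $Y$.

By (\ref{pairs}), the intervals $J_v$ and $J_{\varphi v}$ are consecutive. Gluing them by a reflection closes the gap between them into a new boundary circle. The resulting surface is the previous one with an open disc removed. This happens four times in $Q_1$ and once in $Q_2$. Taking the product with $S^1$ proves the lemma.
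\end{proof}

\begin{proof}[Proof of Lemma \ref{fill}]
Infinitely many slopes on $T_1$ meet the Seifert fiber once. Choose such a slope $\sigma_1\ne\mu_1$. By Lemma \ref{seifert}, filling $Z$ along $\sigma_1$ gives a Seifert manifold over a disc with one exceptional fiber, which is a solid torus. Infinitely many slopes on the boundary of a solid torus yield $M$. Choose such a slope $\sigma_2\neq\mu_2$. By Lemma \ref{fold}, filling $Y$ along $\sigma_1,\sigma_2$ and the meridians $\nu_1,\ldots,\nu_5$ of $c_1,\ldots,c_5$ gives $M$.

There are five disjoint properly embedded annuli in $Y$, joining the tori around the $c_j$ to $T_1$ or $T_2$. The $j$-th annulus has a longitude $\lambda_j$ of $c_j$ at one end, and $\mu_1$ or $\mu_2$ at the other. Let $\tau:Y\to Y$ be the product of the twists along these annuli, with signs chosen so that the four Dehn twists on $T_1$ have the same direction.

Since $\tau^k$ is a homeomorphism, filling $Y$ along the images of our seven slopes again gives $M$. These images are
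$$\nu_j\pm k\lambda_j\ \ (1\leq j\leq5),\qquad \sigma_1\pm4k(\sigma_1\cdot\mu_1)\mu_1,\qquad\sigma_2\pm k(\sigma_2\cdot\mu_2)\mu_2,$$
with signs independent of $k$. The intersection numbers $\sigma_i\cdot\mu_i$ are nonzero. So on every torus the slopes for different $k$ are distinct.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{alt}}\label{s5}

As in \cite{Purcell}, we pass from a link to knots by long Dehn fillings. We use Thurston's hyperbolic Dehn surgery theorem in the following form (\cite{Thurston}, Chapters 5 and 6; \cite{BP}, Chapter E).

Let $N$ be an orientable hyperbolic $3$-manifold of finite volume with at least two cusps, and let $\rho$ be its holonomy. Fill all cusps except a fixed one, along slopes that are pairwise distinct on each filled cusp, to obtain manifolds $N_k$. Then $N_k$ is hyperbolic for large $k$, and $\vol(N_k)$ is less than $\vol(N)$ and converges to it. The holonomies, regarded as representations $\rho_k$ of $\pi_1N$, can be chosen to converge to $\rho$, in such a way that their images $G_k$ converge geometrically to $G=\rho(\pi_1N)$. In particular, every limit point of a sequence $\gamma_k\in G_k$ lies in $G$.

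The following consequence is standard, and we include its proof.

\begin{lem}\label{limit}
Let $\mu$ be a slope on the unfilled cusp. Let $\ell$ and $\ell_k$ be its lengths on the maximal neighborhood of that cusp in $N$ and in $N_k$. Then $\ell_k\to\ell$.
\end{lem}

\begin{proof}
After conjugating by a convergent sequence, we may assume that $\rho(\mu)$ and all $\rho_k(\mu)$ are $z\mapsto z+1$. For $\gamma\in{\rm PSL}(2,\mathbb C)$, let $c(\gamma)$ be its lower left entry, defined up to sign. If $c(\gamma)\ne0$, then $\gamma$ maps the horoball of height $h$ at $\infty$ to one of diameter $1/(h|c(\gamma)|^2)$. Hence
$$\ell=\min\{|c(\gamma)|:\gamma\in G,\ c(\gamma)\ne0\},$$
and likewise for $\ell_k$ and $G_k$. By Shimizu's lemma these minima are at least $1$. Applying $\rho_k\to\rho$ to an element that realizes $\ell$ gives $\limsup\ell_k\le\ell$.

Conversely, take $\gamma_k\in G_k$ with $|c(\gamma_k)|=\ell_k$. The translation lattices at $\infty$ converge to a lattice. So, multiplying $\gamma_k$ on both sides by translations, we can make $\gamma_k(\infty)$ and $\gamma_k^{-1}(\infty)$ bounded without changing $|c(\gamma_k)|$. Since $|c(\gamma_k)|$ is bounded above and below, all entries of $\gamma_k$ are then bounded. Every limit point $\gamma$ lies in $G$ and has $|c(\gamma)|\ge1$, hence $|c(\gamma)|\geq\ell$. Therefore $\liminf\ell_k\ge\ell$.
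\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K_k\subset M$ be the image of $K_\infty$ in the $k$-th filling of Lemma \ref{fill}. Its complement is obtained from the manifold $N$ of Proposition \ref{pro} by filling the other seven cusps, and its meridian is the meridian of $K_\infty$. For large $k$ it is hyperbolic. The volumes are less than $32v_8$ and converge to $32v_8$, so infinitely many distinct knots occur. Lemma \ref{limit} and Proposition \ref{pro} give $\ell(K_k)\to5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alt}]
Write $\ell=\ell(K)$ and fix any point $o\in\mathbb H^3$. Let $b_j$ be the signed distance from $o$ to $\partial H_j$, negative when $o$ is inside $H_j$. Choose an arc $j$ for which $b_j$ is largest. Since the diagram is alternating, this arc passes over a crossing. Let $i$ and $i'$ be the arcs that end there.

Use the upper half-space model in which $m_j$ is $z\mapsto z+1$, and write $o=(z,t)$. Then $H_j$ is the horoball of height $1/\ell$ at $\infty$, so
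$$b_j=\log\frac1{\ell t}.$$
By Lemma \ref{cross}, the centers $u,u'$ of $H_i,H_{i'}$ are finite and $|u-u'|=1$. Both horoballs have Euclidean diameter $d=e^{-\delta}/\ell$, where $\delta\ge0$ is their distance from $H_j$. Hence
$$b_i=\log\frac{|z-u|^2+t^2}{dt},\qquad b_{i'}=\log\frac{|z-u'|^2+t^2}{dt}.$$
At least one of $|z-u|$ and $|z-u'|$ is $1/2$ or more. Since $b_i,b_{i'}\le b_j$, we obtain
$$\frac14<\frac14+t^2\le\frac d\ell=\frac{e^{-\delta}}{\ell^2}.$$
This is the inequality $\ell e^{\delta/2}<2$.
\end{proof}

\appendix
\section{Appendix}

We verify the claim about $\varphi r$ in Lemma \ref{connected}. By (\ref{ra}),
$$\varphi rA_n=B_{n+1},\quad\varphi rB_n=\varphi C_{n+1},\quad\varphi rC_n=\varphi A_{n+2},\quad\varphi rD_n=\varphi D_{n+1}.$$
Reading $\varphi$ from (\ref{phi}) gives the table
$$\begin{array}{c|cccccccc}
n&0&1&2&3&4&5&6&7\\ \hline
\varphi rA_n&B_1&B_2&B_3&B_4&B_5&B_6&B_7&B_0\\
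\varphi rB_n&D_6&C_5&A_0&D_7&A_2&D_1&D_4&C_3\\
\varphi rC_n&A_5&D_0&C_7&D_2&C_1&C_4&A_3&C_6\\
\varphi rD_n&A_6&D_5&C_0&A_7&C_2&A_1&A_4&D_3
\end{array}$$
Therefore $\varphi r$ is the cycle
\begin{align*}
(&A_0\ B_1\ C_5\ C_4\ C_1\ D_0\ A_6\ B_7\ C_3\ D_2\ C_0\ A_5\ B_6\ D_4\ C_2\ C_7\\
&C_6\ A_3\ B_4\ A_2\ B_3\ D_7\ D_3\ A_7\ B_0\ D_6\ A_4\ B_5\ D_1\ D_5\ A_1\ B_2),
\end{align*}
which contains all $32$ elements of $\Omega$.

\end{document}
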